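# A short proof of the polynomial pointwise ergodic theorem for nilpotent groups of every step

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ionescu, Magyar, Mirek and Szarek proved the maximal and pointwise ergodic theorems on $L^p$, $p>1$, for polynomial averages on nilpotent groups of step two, by means of a nilpotent circle method. We give a short proof of their theorem, including the coefficient-independent maximal inequality and the long variational inequality. The proof does not use the circle method, and it works for every step.

## 1. Introduction

Let $T_1,\dots,T_d$ be invertible measure-preserving transformations of a $\sigma$-finite measure space $(X,\mu)$ that generate a nilpotent group of step at most $\kappa$. Let $P_1,\dots,P_d\in\mathbb Z[n]$ have degree at most $D$, with $P_i(0)=0$. Put
$$T(n)=T_1^{P_1(n)}\cdots T_d^{P_d(n)},\qquad A_Nf=\frac1{2N+1}\sum_{|n|\le N}f\circ T(n).$$

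**Theorem 1.** *If $1<p<\infty$ and $f\in L^p(X)$, then $A_Nf$ converges almost everywhere and in $L^p(X)$. For $1<p\le\infty$,*
$$\Big\|\sup_{N\ge1}|A_Nf|\Big\|_p\le C(d,D,\kappa,p)\,\|f\|_p .$$

We deduce this from a quantitative statement. Fix $\tau\in(1,2]$, and let $\nu_k$, $k\ge1$, be probability measures on $\mathbb Z$ with
$$\operatorname{supp}\nu_k\subset[-C_0\tau^k,C_0\tau^k],\qquad \sum_n|\nu_k(n+1)-\nu_k(n)|\le C_0\tau^{-k}.\tag{1}$$
Put $M_kf=\sum_n\nu_k(n)\,f\circ T(n)$ and
$$V^\rho(x_k)=\sup_k|x_k|+\sup_{k_0<\dots<k_J}\Big(\sum_j|x_{k_{j+1}}-x_{k_j}|^\rho\Big)^{1/\rho}.$$

**Theorem 2.** *If $1<p<\infty$ and $\rho>\max(p,p/(p-1))$, then $\|V^\rho(M_kf)\|_p\le C\|f\|_p$, where $C$ depends only on $d,D,\kappa,\tau,C_0,p,\rho$.*

### Previous results

Bourgain [2] proved the commutative case of Theorem 1. Recent work on that case includes a short proof [10] based on the Ionescu–Wainger multiplier theorem. Special step-two cases were treated in [7, 15], and Walsh [19] proved norm convergence on probability spaces for every step.

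The best previous result is the case $\kappa=2$, due to Ionescu, Magyar, Mirek and Szarek [5, Theorems 1.2 and 1.3]. Their proof, surveyed in [6], is the only one I know of. Higher step is posed as an open problem in [5, 6], and [9] records step two as the only known nilpotent case.

### What is new

The proof in [5] starts from the nilpotent Weyl, Gauss sum and oscillatory integral estimates of [8]. It applies the circle method in two stages, each with minor arc and transition estimates, and derives asymptotic formulas for the kernels of high powers of $T^*T$. It also needs variational estimates on a Lie group and a shifted maximal inequality.

None of this is used here. After a choice of coordinates (§2), the proof has three steps.

1. Van der Corput differencing shows that $M_k^*f$ is, up to a small error, a sum of a few functions that vary slowly along congruence subgroups (§3). The only Fourier analysis is the spectral theorem for one unitary operator.
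2. This decomposition and the Schur test give an $L^2$ estimate with exponential gain (§4).
3. A moment argument gives an $L^p$ estimate with linear loss (§5).

The argument never distinguishes between steps. It therefore proves the linear case of the Furstenberg–Bergelson–Leibman conjecture [1, §5.5] for all nilpotent groups.

### Tools and credits

We use textbook functional analysis and the Malcev correspondence. The only other result quoted is **Lépingle's inequality** ([12]; see [16] for $\sigma$-finite spaces): if $(\mathcal F_k)$ is a monotone sequence of $\sigma$-finite $\sigma$-algebras and $\rho>2$, then
$$\|V^\rho(\mathbb E[f\mid\mathcal F_k])\|_2\le C_\rho\|f\|_2 .$$

Several ideas are borrowed, and are proved here in the form needed.

- Factorial moduli, the split into small and large scales, and the small-scale moment argument come from Bourgain [2], and are also used in [5]. Multiplier asymptotics are avoided in a related problem in [14].
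- Lemma 3 is an algebraic version of the submersion property of iterated products used by Christ [3].
- Applying an inverse theorem to a dual function ("stashing"), and then using Hahn–Banach, are devices from additive combinatorics; see [4, 17, 11].
- The subadditive norm in §2 is Guivarc'h's [13], and the martingale in §4 is Rota's [18].

**Notation.** The constants $C,c>0$ and those implied by $\lesssim$ may change from line to line. They depend only on $d,D,\kappa,\tau,C_0$ and the exponents. An unadorned $\|\cdot\|$ is the norm, or operator norm, of $L^2(X)$. We write $e(\theta)=e^{2\pi i\theta}$ and $\|\theta\|_{\mathbb T}=\operatorname{dist}(\theta,\mathbb Z)$.

## 2. The group

### 2.1. A universal curve

A nilpotent Lie algebra over $\mathbb Q$ is a group under the Baker–Campbell–Hausdorff product, which we write multiplicatively. The identity is $0$, powers are $g^t=tg$, and $g\mapsto h^{-1}gh$ is the linear map $e^{-\operatorname{ad}h}$.

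Take the free $\kappa$-step nilpotent Lie algebra over $\mathbb Q$ on generators $x_{il}$, where $1\le i\le d$ and $1\le l\le D$. Grade it by giving $x_{il}$ weight $l$. The $x_{il}$ freely generate a free $\kappa$-step nilpotent group. So if $P_i(n)=\sum_lc_{il}n^l$, then $x_{il}\mapsto T_i^{c_{il}}$ defines an action of that group on $X$. Write $gf=f\circ g^{-1}$ and
$$a(n)=\Big(\prod_{i=1}^d\prod_{l=1}^D x_{il}^{\,n^l}\Big)^{-1}.$$
Then $a(n)f=f\circ T(n)$, and the curve $a$ depends only on $d,D,\kappa$.

Call a polynomial map into the Lie algebra *homogeneous* if, for each $w$, its component of weight $w$ is a form of degree $w$. Products and inverses of homogeneous maps are homogeneous. Thus $a(n)=\sum_wn^wy_w$ with $y_w$ of weight $w$. Let $\mathfrak g=\bigoplus_w\mathfrak g_w$ be the graded subalgebra generated by the $y_w$, and let $m=\dim\mathfrak g$.

### 2.2. Coordinates adapted to differencing

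For $n=(n_1,\dots,n_{2m+2})$, put
$$W(n)=a(n_1)^{-1}a(n_2)\cdots a(n_{2m+1})^{-1}a(n_{2m+2}).$$
For a group-valued map $V$, let $\partial_{j,h}V(n)=V(n)^{-1}V(n+h\mathbf e_j)$, where $\mathbf e_j$ is the $j$th unit vector. For $\mathbf j=(j_1,\dots,j_w)$, put
$$W_{\mathbf j}(n,h)=\partial_{j_w,h_w}\cdots\partial_{j_1,h_1}W(n).$$
This map is homogeneous in $(n,h)$. It vanishes whenever some $h_l=0$, so it is divisible by $h_1\cdots h_w$. Hence
$$W_{\mathbf j}(n,h)=h_1\cdots h_w\,\zeta_{\mathbf j}+(\text{terms of weight}>w)$$
for a constant $\zeta_{\mathbf j}\in\mathfrak g_w$.

**Lemma 3.** *The vectors $\zeta_{\mathbf j}$, with $\mathbf j$ of length $w$, span $\mathfrak g_w$.*

*Proof.* Write $\partial_{j,h}W(n)=h\,\omega_j(n)+O(h^2)$. To first order at $0$ the group law is addition. So the coefficient of $h_1$ in $W_{\mathbf j}$ is an ordinary iterated difference of $\omega_{j_1}$. The weight $w$ component of $\omega_{j_1}$ is a form of degree $w-1$, and $\zeta_{\mathbf j}$ is therefore its partial derivative in $n_{j_2},\dots,n_{j_w}$. It suffices to show that the values of the maps $\omega_j$ span $\mathfrak g$.

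Write $a(t)^{-1}a(t+h)=h\,\omega(t)+O(h^2)$. Let $\mathfrak v_l$ be the span of all $g^{-1}\omega(t)g$, where $g$ is a product of $l$ values of $a$. Setting the odd-numbered variables to zero shows that $\mathfrak v_m$ lies in the span of the values of $\omega_2$.

We have $\mathfrak v_{l+1}=\sum_te^{-\operatorname{ad}a(t)}\mathfrak v_l\supset\mathfrak v_l$, so counting dimensions gives $\mathfrak v_{m+1}=\mathfrak v_m$. Thus $\mathfrak v_m$ is invariant under the unipotent maps $e^{-\operatorname{ad}a(t)}$, hence under their logarithms, hence under each $\operatorname{ad}y_w$. So it is an ideal.

Modulo $[\mathfrak g,\mathfrak g]$ we have $\omega(t)=\sum_w wt^{w-1}y_w$, and so $\mathfrak v_m+[\mathfrak g,\mathfrak g]=\mathfrak g$. The quotient $\mathfrak g/\mathfrak v_m$ is then both nilpotent and perfect, hence zero. ∎

Choose a basis of $\mathfrak g$ among the $\zeta_{\mathbf j}$, with weights $w_1\le\dots\le w_m$. Multiplying the $i$th coordinate by $b^{2w_i-1}$, for every $i$, multiplies the coefficient of each monomial of degree $r$ in the group law by $b^{r-1}$. Do this with a sufficiently divisible positive integer $b$. Then the group law and $a$ have integer coefficients.

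Call the rescaled basis $z_1,\dots,z_m$. For each $i$ there are a tuple $\mathbf j$ of length $w_i$ and an integer $b_i\ge1$ such that
$$W_{\mathbf j}(n,h)\equiv z_i^{\,b_ih_1\cdots h_{w_i}}\quad\text{modulo the ideal }\operatorname{span}(z_{i+1},\dots,z_m).\tag{2}$$

Let $\Gamma=\mathbb Z^m$ be the group of integer points. For $q\ge1$ and $1\le i\le m+1$ it has the normal subgroups
$$\Gamma_q^i=\{g\in q\mathbb Z^m: g_1=\dots=g_{i-1}=0\},\qquad \Gamma_q=\Gamma_q^1 .$$
The cosets of $\Gamma_q$ are the residue classes modulo $q$.

So far only the subgroup $\Gamma'$ generated by $a(\mathbb Z)$ is known to act on $X$. The induced $\Gamma$-space $(\Gamma\times X)/\Gamma'$ is a countable disjoint union of copies of $X$, and it contains $X$ as a $\Gamma'$-invariant subset. Extending functions by zero, **we may assume that $\Gamma$ acts on $X$.**

### 2.3. Measures and slowly varying functions

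Put $|g|=\max_i|\epsilon^{2w_i-1}g_i|^{1/w_i}$ for a small fixed $\epsilon>0$. Then
$$|g^{-1}|=|g|,\qquad |gh|\le|g|+|h|.$$
Indeed, every nonlinear monomial in $(gh)_i$ involves both $g$ and $h$. By the rescaling rule above, with $w=w_i$,
$$|\epsilon^{2w-1}(gh)_i|\le|g|^w+|h|^w+C\epsilon\sum_{0<l<w}|g|^l|h|^{w-l}\le(|g|+|h|)^w.$$

Put also $\alpha=1/w_m$ and $d_N(g)=\max_i|g_i/N^{w_i}|^\alpha$. Then
$$\min\Big(1,\frac{|g|}N\Big)\lesssim d_N(g),\quad \min(1,d_N(g))\lesssim\Big(\frac{|g|}N\Big)^\alpha,\quad d_N(h^{-1}gh)\lesssim\Big(1+\frac{|h|}N\Big)d_N(g).\tag{3}$$
By dilation it suffices to check these for $N=1$. The first two hold because $\alpha\le\alpha w_i\le1$. The third holds because the entries of $e^{-\operatorname{ad}h}$ are $O((1+|h|)^{w_m})$.

A *measure* is a real $\lambda\in\ell^1(\Gamma)$, acting as the operator $\sum_g\lambda(g)g$. Products are convolutions, $\lambda^*(g)=\lambda(g^{-1})$, and $\mathrm{Id}$ is the unit mass at the identity. We say that $\lambda$ has **scale $L$** if
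$$\sum_g|\lambda(g)|\,(1+|g|/L)\lesssim1 .$$
This property is preserved by adjoints and by boundedly many sums and products. The measure $M_k=\sum_n\nu_k(n)a(n)$ has scale $\tau^k$.

Let $\Lambda$ be one of the groups $\Gamma_q^i$. Write $[\lambda]_\Lambda$ for the image of $\lambda$ in $\ell^1(\Gamma/\Lambda)$, and put $[\lambda]_q=[\lambda]_{\Gamma_q}$. Define
$$\|v\|_{\Lambda,N}=\|v\|+\sup_{0\ne g\in\Lambda}\frac{\|gv-v\|}{d_N(g)} .$$
This norm increases with $\Lambda$ and with $N$.

Finally, let $H=H_{\Lambda,L}$ be the symmetric probability measure on $\Lambda$ proportional to $e^{-|g|/L}$. Uniformly in $\Lambda$ and $L>0$,
$$gH\le e^{|g|/L}H\quad(g\in\Lambda),\qquad \sum_gH(g)e^{|g|/(2L)}\lesssim1 .\tag{4}$$
The first bound is the triangle inequality. For the second, note that balls are coordinate boxes. So dilating a ball about $0$ by $t\ge1$ multiplies its number of points in $\Lambda$ by $O(t^C)$.

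In particular, $H$ has scale $L$, and $\|gH-H\|_{\ell^1}\lesssim\min(1,|g|/L)$ for $g\in\Lambda$.

**Lemma 4.** *Let $0<L\le N$, and let $\lambda$ have scale $L$. Then:*

(a) $\|\lambda v\|_{\Lambda,N}\lesssim\|v\|_{\Lambda,N}$;

(b) $\|\lambda v\|\lesssim\big(\|[\lambda]_\Lambda\|_{\ell^1}+(L/N)^\alpha\big)\|v\|_{\Lambda,N}$;

(c) $\|H_{\Lambda,L}v\|_{\Lambda,N}\lesssim(N/L)\|v\|$.

*Proof.* For (a), use $\|ghv-hv\|=\|h^{-1}ghv-v\|$, the normality of $\Lambda$, and (3).

For (b), choose an element of least norm in each coset, and let $\bar g$ be the one in $g\Lambda$. Since $|\bar g^{-1}g|\le2|g|$, (3) gives
$$\|gv-\bar gv\|\lesssim(|g|/N)^\alpha\|v\|_{\Lambda,N}\le(L/N)^\alpha(1+|g|/L)\|v\|_{\Lambda,N}.$$
Sum this against $|\lambda(g)|$, and use $\|\sum_g\lambda(g)\bar gv\|\le\|[\lambda]_\Lambda\|_{\ell^1}\|v\|$.

For (c), use $\min(1,|g|/L)\lesssim(N/L)d_N(g)$. ∎

We need two equidistribution facts. By (1),
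$$\nu_k(b+q\mathbb Z)=1/q+O(\tau^{-k}),\qquad\text{so}\qquad\|[M_j-M_k]_q\|_{\ell^1}\lesssim q\tau^{-j}\quad(j\le k).\tag{5}$$
Next, each element of the image of $\Gamma_Q$ in $\Gamma/\Gamma_q$ has a representative $g\in\Gamma_Q$ with $|g|\lesssim qQ$. Averaging the bound for $gH-H$ over these representatives shows that $[H_{\Gamma_Q,L}]_q$ is within $O(qQ/L)$ of the uniform measure on that image. Hence
$$\|[H_{\Gamma_Q,L}-H_{\Gamma_Q,L'}]_q\|_{\ell^1}\lesssim qQ/L\qquad(L\le L').\tag{6}$$

## 3. The structure of one average

In this section $M=M_k$ and $N=\tau^k$. The parameters $\eta,\delta$ lie in $(0,1/2]$, so constants can be absorbed into their powers.

Let $t_1,t_2,\dots$ be independent random variables, each the difference of two independent uniform elements of $\{1,\dots,J\}$. The following classical core of Weyl's inequality is our only exponential sum estimate.

**Lemma 5.** *Let $1\le w\le w_m$. Then $0\le\mathbb E\,e(\theta t_1\cdots t_w)\le1$. If this expectation is at least $\eta$, then $\|q\theta\|_{\mathbb T}\le\eta^{-C}J^{-w}$ for some $1\le q\le\eta^{-C}$.*

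*Proof.* We first prove Vinogradov's lemma. Suppose $\gamma\le1$, and $\|t\theta\|_{\mathbb T}\le\varepsilon\le\gamma/16$ for at least $\gamma J\ge2$ integers $t\in(-J,J)$. We claim that
$$\|q\theta\|_{\mathbb T}\le64\varepsilon/(\gamma^2J)\quad\text{for some }1\le q\le4/\gamma.$$
Two of these integers differ by some $q\le4/\gamma$, so $\beta=\|q\theta\|_{\mathbb T}\le2\varepsilon$. Assume $\beta>0$. Some residue class modulo $q$ contains at least $\gamma J/q$ of the integers. Along this class, $t\theta$ moves around $\mathbb T$ in steps of length $\beta$. Counting its visits to $[-\varepsilon,\varepsilon]$ gives
$$\gamma J/q\le(2J\beta/q+2)(4\varepsilon/\beta),$$
and the claim follows.

For the lemma, we may assume that $J$ exceeds a large power of $1/\eta$, since otherwise $q=1$ works. Averaging in $t_w$ gives a Fejér kernel, which lies between $0$ and $\min\big(1,(2J\|\theta t_1\cdots t_{w-1}\|_{\mathbb T})^{-2}\big)$. So the following holds for $l=w-1$:

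> For some $q\le\eta^{-C}$, we have $\|q\theta t_1\cdots t_l\|_{\mathbb T}\le\eta^{-C}J^{l-w}$ with probability at least $\eta^C$.

Suppose it holds for some $l\ge1$. With probability at least $\eta^C/2$ in $(t_1,\dots,t_{l-1})$, the conditional probability of the event is at least $\eta^C/2$. Each value of $t_l$ has probability at most $1/J$, so Vinogradov's lemma applies in $t_l$. Pigeonholing the resulting denominator gives the statement for $l-1$. The case $l=0$ is the conclusion. ∎

The next lemma gains one coordinate.

**Lemma 6.** *Let $1\le i\le m$ and $q\le1/\eta$. Suppose $\|u\|_{\Gamma_q^{i+1},N}\le1$ and $\|Mu\|\ge\eta$. Then there are $q'\le\eta^{-C}$ and $v$ such that $\|v\|_{\Gamma^i_{q'},N}\le1$ and $|\langle u,v\rangle|\ge\eta^C$.*

*Proof.* Since $d_N(g)\ge1/N$ for $g\in\Gamma\setminus\{0\}$, the choice $v=u/(3N)$ works if $N\le\eta^{-C}$. So assume that $N$ exceeds a large power of $1/\eta$. Put $w=w_i$, let $\varepsilon$ be a large power of $\eta$, and set $J=\lfloor\varepsilon N/q\rfloor$ and $h_l=qt_l$.

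*Differencing.* Let $n_1,\dots,n_{2m+2}$ be independent with law $\nu_k$. For a $\Gamma$-valued map $V$, put $\Psi(V)=\mathbb E_n\langle V(n)u,u\rangle$. By Jensen's inequality,
$$\Psi(W)=\langle(M^*M)^{m+1}u,u\rangle\ge\eta^{2m+2}.$$
By (1), shifting $n_j$ by at most $\varepsilon N$ changes the law of $n$ by $O(\varepsilon)$ in total variation. So Cauchy–Schwarz gives
$$|\Psi(V)|^2\le\mathbb E_n\Big\|\frac1J\sum_{t=1}^JV(n+qt\mathbf e_j)u\Big\|^2+O(\varepsilon)=\operatorname{Re}\mathbb E_{h_1}\Psi(\partial_{j,h_1}V)+O(\varepsilon).$$
Apply this $w$ times, in the directions $\mathbf j$ of (2), to obtain
$$\eta^{(2m+2)2^w}\le\operatorname{Re}\mathbb E_{n,h}\langle W_{\mathbf j}(n,h)u,u\rangle+O(\varepsilon).$$

Write $W_{\mathbf j}(n,h)=z_i^{b_ih_1\cdots h_w}g$. The coordinate $g_l$ is an integer form of degree $w_l$ in $(n,h)$. It is divisible by $h_1$, and by (2) it vanishes for $l\le i$. Thus $g\in\Gamma_q^{i+1}$ and $d_N(g)\lesssim\varepsilon^\alpha$, so $\|gu-u\|\lesssim\varepsilon^\alpha$. By the choice of $\varepsilon$,
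$$\operatorname{Re}\mathbb E_h\langle z_i^{b_ih_1\cdots h_w}u,u\rangle\ge\eta^C.$$

*The spectral theorem.* Let $\sigma_u$ be the spectral measure of $u$ for the unitary operator $z_i$. It has mass at most $1$, and
$$\int_{\mathbb T}\mathbb E\,e(b_iq^w\theta\,t_1\cdots t_w)\,d\sigma_u(\theta)\ge\eta^C.$$
The integrand is therefore at least $\eta^C/2$ on a set of measure at least $\eta^C/2$. Apply Lemma 5 on this set and pigeonhole the denominator. We obtain $R\le\eta^{-C}$ and a multiple $q'\le R$ of $q$ such that
$$\sigma_u\{\theta:\|q'\theta\|_{\mathbb T}\le RN^{-w}\}\ge\eta^C.$$
Let $E$ be the average of $z_i^{q't}$ over $1\le t\le N^w/(10R)$, and put $v=EE^*u$. The multiplier of $E$ has modulus at least $1/2$ on the set just displayed, so $\langle u,v\rangle\ge\eta^C$.

It remains to bound $\|v\|_{\Gamma^i_{q'},N}$. The measure $E$ has scale $N$, so $\|v\|_{\Gamma_q^{i+1},N}\lesssim1$ by Lemma 4(a). Let $g\in\Gamma^i_{q'}$ with $d_N(g)\le1$. Then $g=z_i^{g_i}g'$, where $g'\in\Gamma^{i+1}_{q'}$ and, by homogeneity of the group law, $d_N(g')\lesssim d_N(g)$. Hence
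$$\|gv-v\|\le\|g'v-v\|+\|z_i^{g_i}E-E\|_{\ell^1}\lesssim d_N(g)+R|g_i|N^{-w}\lesssim R\,d_N(g).$$
The resulting bound is trivial if $d_N(g)>1$. Dividing $v$ by $CR$ completes the proof. ∎

**Lemma 7.** *Suppose $\|f\|\le1$ and $\|Mf\|\ge\delta$. For each $1\le i\le m+1$ there are $q\le\delta^{-C}$ and $v$ such that $\|v\|_{\Gamma^i_q,N}\le1$ and $|\langle f,v\rangle|\ge\delta^C$.*

*Proof.* We use downward induction on $i$. For $i=m+1$ the group is trivial and $v=f$ works.

Assume the statement for $i+1$, and put $F=M^*Mf$. Then
$$\|MF\|\ge\langle MF,Mf\rangle=\|F\|^2\ge\langle F,f\rangle^2\ge\delta^4 .$$
So there are $\Lambda=\Gamma_q^{i+1}$, with $q\le\delta^{-C}$, and $v_1$ such that $\|v_1\|_{\Lambda,N}\le1$ and $|\langle F,v_1\rangle|\ge\delta^C$.

Let $H=H_{\Lambda,L}$, where $L/N$ is a large power of $\delta$. Lemma 4(b) gives $\|Hv_1-v_1\|\lesssim(L/N)^\alpha$, and so $\|HF\|\ge|\langle F,Hv_1\rangle|\ge\delta^C$. The function $u=H^2F$ satisfies $\|u\|_{\Lambda,N}\le\delta^{-C}$ by Lemma 4(c), and
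$$\|Mu\|\ge\langle Mu,Mf\rangle=\|HF\|^2\ge\delta^C.$$
Apply Lemma 6 to a multiple of $u$. It gives $q'\le\delta^{-C}$ and $v_2$ such that $\|v_2\|_{\Gamma^i_{q'},N}\le1$ and
$$\delta^C\le|\langle u,v_2\rangle|=|\langle f,M^*MH^2v_2\rangle| .$$
By Lemma 4(a), a constant multiple of $M^*MH^2v_2$ is the required $v$. ∎

**Proposition 8.** *If $\|f\|\le1$ and $R\ge1$, then*
$$M_k^*f=v_0+\sum_{1\le q\le R}v_q,\qquad\|v_0\|\lesssim R^{-c},\qquad\|v_q\|_{\Gamma_q,\tau^k}\le R .$$

*Proof.* Put $\delta=R^{-1/C}$, with $C$ from the case $i=1$ of Lemma 7. If $\delta>1/2$, take $v_0=M^*f$.

Otherwise let $\mathcal C$ be the set of sums as above with $\|v_0\|\le\delta$. It is convex, balanced and weakly compact. If $M^*f\notin\mathcal C$, Hahn–Banach gives a unit vector $\phi$ with
$$1\ge\|M\phi\|\ge|\langle\phi,M^*f\rangle|>\sup_{y\in\mathcal C}|\langle\phi,y\rangle|\ge\delta .$$
Lemma 7 then gives $v$ with $Rv\in\mathcal C$ and $|\langle\phi,Rv\rangle|\ge1$, a contradiction. ∎

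Combining Proposition 8 with Lemma 4(a) and (b) gives the following. If $\lambda$ has scale $L\le\tau^k$ and $\lambda'$ has scale $\tau^k$, then for all $R\ge1$,
$$\|\lambda\lambda'M_k^*\|\lesssim R^{-c}+R^2\Big((L/\tau^k)^\alpha+\max_{q\le R}\|[\lambda]_q\|_{\ell^1}\Big).\tag{7}$$

## 4. The $L^2$ estimate

For $s\ge1$, put $Q_s=\lfloor2^{s/2}\rfloor!$ and
$$G_{s,k}=\begin{cases}\mathrm{Id},&k<2^s,\\ H_{\Gamma_{Q_s},\,\tau^{k-s}},&k\ge2^s.\end{cases}$$
Put $G_{0,k}=0$ and $M_{s,k}=M_kG_{s,k}$. Then
$$M_k=\sum_{s\ge0}(M_{s+1,k}-M_{s,k}),\tag{8}$$
and the sum is finite for each $k$.

**Proposition 9.** *For $s\ge0$ and $\rho>2$,*
$$\|V^\rho(M_{s+1,k}f-M_{s,k}f)\|\lesssim2^{-cs}\|f\|.$$

*Proof.* Put $K=2^s$, $Q=Q_{s+1}$, $\lambda_k=G_{s+1,k}-G_{s,k}$ and $B_k=M_k\lambda_k$. Since $\log Q=o(K)$, we have $Q\tau^s\lesssim\tau^{K/2}$. As $B_k=0$ for $k<K$, it suffices to treat the ranges $K\le k<2K$ and $k\ge2K$ separately.

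We first note that
$$\|B_k\|\lesssim K^{-c}.\tag{9}$$
This is trivial for $s=0$. For $s\ge1$ and $k\ge K$, the measure $\lambda_k$ is symmetric, has scale $\tau^{k-s}$, and is a difference of probability measures on $\Gamma_{Q_s}$. So $[\lambda_k]_q=0$ for $q\le2^{s/2}$. Now apply (7) to $B_k^*=\lambda_kM_k^*$, with $R$ a small power of $K$.

Next, if $j\le k$ lie in the same range, (5) and (6) give
$$\|[B_j-B_k]_q\|_{\ell^1}\lesssim qQ\tau^{s-j}\lesssim q\tau^{-j/2}.\tag{10}$$

Finally, the Schur test gives, for any operators $Z_j$,
$$\sum_j\|Z_jf\|^2\le\Big(\sup_j\sum_k\|Z_jZ_k^*\|\Big)\|f\|^2.\tag{11}$$

**The range $K\le k<2K$.** For an interval $I=[j,j']$ in this range, put $D_I=B_{j'}-B_j$. Let $I'=[k,k']$ be another such interval, with $\Delta=k-j'\ge0$. Then $D_{I'}^*=\lambda_{k'}M_{k'}^*-\lambda_kM_k^*$, so (7) and (10) give
$$\|D_ID_{I'}^*\|\lesssim R^{-c}+R^2(\tau^{-\alpha\Delta}+R\tau^{-K/2}).$$
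Take $R$ to be a small power of $\tau^\Delta$. Using $\Delta\le K$ and (9), we get
$$\|D_ID_{I'}^*\|\lesssim\min(K^{-c},\tau^{-c\Delta}).$$

Let $\mathcal D_l$ be the family of intervals $[2^lt,2^l(t+1)]$, $t\in\mathbb Z$, contained in $[K,2K)$. By (9) and (11),
$$\sum_{I\in\mathcal D_l}\|D_If\|^2\lesssim K^{-c}\|f\|^2.$$
Every interval with integer endpoints splits into dyadic intervals, at most two of each length. This gives the Rademacher–Menshov inequality
$$V^2(B_kf:K\le k<2K)\lesssim|B_Kf|+\sum_{l=0}^s\Big(\sum_{I\in\mathcal D_l}|D_If|^2\Big)^{1/2}.$$
The right side has norm $O((s+1)K^{-c}\|f\|)$, as required.

**The range $k\ge2K$.** Put $H_j=H_{\Gamma_Q,\tau^j}$ and
$$\Pi_k=H_1\cdots H_kH_k\cdots H_1 .$$
This is a symmetric probability measure on $\Gamma_Q$. First moments of probability measures are subadditive under convolution, so $H_1\cdots H_{k-1}$ and $\Pi_k$ have scale $\tau^k$. We claim that
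$$\|\Pi_kf\|_{\Gamma_Q,\tau^k}\lesssim\|f\|,\qquad\|V^\rho(\Pi_kf)\|\lesssim\|f\|.\tag{12}$$
The first bound follows from Lemma 4(a) and (c).

For the second, let $\xi_j$ be independent with laws $H_j$, defined on a probability space $\Omega$. On $X\times\Omega$, let $Y_k=\xi_k\cdots\xi_1x$, and let $\mathcal F_k$ be generated by $Y_k,\xi_{k+1},\xi_{k+2},\dots$. These $\sigma$-algebras decrease. Since $(x,\xi)\mapsto(Y_k,\xi)$ preserves measure, they are $\sigma$-finite and
$$\mathbb E[f\mid\mathcal F_k]=(H_k\cdots H_1f)(Y_k).$$
Integrating this over $\Omega$ gives $\Pi_kf(x)$. So the second bound follows from the inequalities of Minkowski and Lépingle.

By (10), $[B_k]_Q$ converges at the rate $Q\tau^{-k/2}\lesssim\tau^{-k/4}$. We can therefore choose measures $\varepsilon_k$, supported on $[0,Q)^m$, such that $\|\varepsilon_k\|_{\ell^1}\lesssim\tau^{-k/4}$ and $[B_k-\varepsilon_k]_Q$ does not depend on $k$. Put $\sigma=B_{2K}-\varepsilon_{2K}$, and define $Z_k$ by
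$$B_k=\Pi_k\sigma+\varepsilon_k+Z_k .$$
By (9), $\|\sigma\|\lesssim K^{-c}$. So the first term contributes $O(K^{-c}\|f\|)$ by (12). The second does too, by summing the norms of the $\varepsilon_k$.

The measure $Z_k$ has scale $\tau^k$, with $[Z_k]_Q=0$ and $\|Z_k\|\lesssim K^{-c}$. Moreover,
$$(Z_k+\varepsilon_k)^*f=\lambda_kM_k^*f-\sigma^*\Pi_kf .$$
By Lemma 4(a), (c) and (12), this function has $\|\cdot\|_{\Gamma_Q,\tau^k}$ norm $O(\tau^s\|f\|)$. For $2K\le j\le k$, Lemma 4(b) now gives
$$\|Z_jZ_k^*\|\lesssim\tau^{s-\alpha(k-j)}+\tau^{-k/4}.$$
Hence $\|Z_jZ_k^*\|\lesssim\min(K^{-c},\tau^{s-c|k-j|})$ for all $j,k\ge2K$. By (11),
$$\|V^\rho(Z_kf)\|^2\lesssim\sum_k\|Z_kf\|^2\lesssim(s+1)K^{-c}\|f\|^2 .\qquad∎$$

## 5. The $L^p$ estimate

**Lemma 10.** *Let $r\ge2$ be an integer and $\mathcal K\subset\mathbb N$ a finite set. Let $S$ and $S_k$, $k\in\mathcal K$, be probability measures on $\Gamma$. Given disjoint sets $F_k\subset X$ whose union $F$ has finite measure, put*
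$$u_k=S_k^*1_{F_k},\qquad U=\sum_ku_k,\qquad U_j=\sum_{k>j}u_k .$$
*Suppose that, for every such family of sets,*
$$\sum_j\int_{F_j}S_j(U_j^{r-1})\lesssim\int_FS(U^{r-1})+\mu(F).\tag{13}$$
*Then $\|\max_k|S_kf|\|_p\lesssim\|f\|_p$ for $p>r'=r/(r-1)$.*

*Proof.* Since $0\le u_j\le1$,
$$U^r=\sum_j\big((U_j+u_j)^r-U_j^r\big)\lesssim\sum_ju_j(U_j^{r-1}+1).$$
Integrating, and using (13) and Hölder's inequality, we get
$$\|U\|_r^r\lesssim\mu(F)^{1/r}\|U\|_r^{r-1}+\mu(F).$$
As $\|U\|_r$ is finite, it follows that $\|U\|_r\lesssim\mu(F)^{1/r}$.

Now let $0\le f\in L^{r'}$ and $t>0$. Let $F_k$ be the set where $k$ is the first index with $S_kf>t$. Then
$$t\mu(F)\le\int fU\lesssim\|f\|_{r'}\mu(F)^{1/r}.$$
This is the weak type $(r',r')$ inequality. Interpolate with the trivial $L^\infty$ bound. ∎

**Proposition 11.** *For $s\ge1$ and $p>1$, we have $\|\sup_k|M_{s,k}f|\|_p\lesssim s\|f\|_p$.*

*Proof.* Fix $r$ with $r'<p$. Put $K=2^s$ and $\ell=C_*s$, where $C_*$ is a large integer constant. The indices $k<\ell$ contribute at most $\ell\|f\|_p$.

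Split the other indices into $2\ell$ classes, according to their residue modulo $\ell$ and to whether $k<K$. It suffices to verify (13) for $S_k=M_{s,k}$, when $\mathcal K$ is a finite subset of one class.

**Classes with $k\ge K$.** Put $Q=Q_s$, so that $Q\lesssim\tau^K$, and let $S=Q^{-1}\sum_{b=1}^Qa(b)$.

Since $u_k=G_{s,k}M_k^*1_{F_k}$, (4) gives the pointwise inequality $gu_k\le\exp(|g|\tau^{s-k})u_k$ for $g\in\Gamma_Q$. Fix $j\in\mathcal K$ and put $\Phi=U_j^{r-1}$. Every index in $U_j$ is at least $j+\ell$, and $\tau^{\ell-s}\ge2r$ if $C_*$ is large. So
$$g\Phi\le e^{|g|/(2\tau^j)}\Phi\qquad(g\in\Gamma_Q).$$
By (4), it follows that $G_{s,j}\Phi\lesssim\Phi$.

If $n\in\operatorname{supp}\nu_j$ and $n\equiv b\pmod Q$ with $1\le b\le Q$, then $a(n)=a(b)g$ with $g\in\Gamma_Q$ and $|g|\lesssim\tau^j$. Hence $a(n)\Phi\lesssim a(b)\Phi$. By (5), each residue class has $\nu_j$-mass $O(1/Q)$. Therefore
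$$S_j\Phi\lesssim M_j\Phi\lesssim S\Phi\le S(U^{r-1}),$$
which gives (13).

**Classes with $\ell\le k<K$.** Here $S_k=M_k$, and we take $S=M_\ell$. After rescaling $\mu$, we may assume $\mu(F)=1$. We show that
$$\Big|\int_{F_j}(M_j-M_\ell)(u_{k_1}\cdots u_{k_{r-1}})\Big|\lesssim K^{-r}\tag{14}$$
whenever all indices lie in $\mathcal K$ and $k_1,\dots,k_{r-1}>j$. There are at most $K^r$ such tuples, and $U_j\le U$, so (13) will follow.

Put $N=\tau^{j+\ell}$, so that $N\le\tau^{k_l}$ for each $l$. The integral in (14) equals $\int\phi\,u_{k_1}\cdots u_{k_{r-1}}$, where $\phi=(M_j-M_\ell)^*1_{F_j}$ satisfies $\|\phi\|_2,\|\phi\|_\infty\le2$.

Apply Proposition 8 to $u_{k_l}$ with a parameter $R_l$. Take real parts, and truncate each $v_q$, $q\ge1$, at the levels $\pm R_l^4$. Truncation is $1$-Lipschitz and commutes with the action, so it does not increase $\|v_q\|_{\Gamma_q,N}$. It changes $v_q$ by at most $R_l^{-4}\|v_q\|^2\le R_l^{-2}$ in $L^1$. Thus
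$$u_{k_l}=\sum_{1\le q\le R_l}v_{l,q}+O_{L^2}(R_l^{-c})+O_{L^1}(R_l^{-1}),\qquad\|v_{l,q}\|_\infty\le R_l^4,\quad\|v_{l,q}\|_{\Gamma_q,N}\le R_l .$$

Replace $u_{k_1},u_{k_2},\dots$ in turn by these sums. The factors not yet replaced are bounded by $1$. So the $l$th replacement changes the integral by
$$O\big((R_1\cdots R_{l-1})^5R_l^{-c}\big).$$
Choose $R_1,R_2,\dots$ successively as fixed powers of $K$ so that each change is $O(K^{-r})$. These choices do not depend on $C_*$.

Let $R=R_1\cdots R_{r-1}$. What remains is a sum of at most $R$ terms $\int_{F_j}(M_j-M_\ell)v$, where $v=\prod_lv_{l,q_l}$. Put $q=\prod_lq_l\le R$. Then $\Gamma_q\subset\Gamma_{q_l}$ for each $l$, so telescoping the product gives $\|v\|_{\Gamma_q,N}\lesssim R^4$. By Lemma 4(b) and (5),
$$\|(M_j-M_\ell)v\|\lesssim(q\tau^{-\ell}+\tau^{-\alpha\ell})R^4 .$$
The total is $O(R^6\tau^{-\alpha\ell})$, which is $O(K^{-r})$ if $C_*$ is large. This proves (14). ∎

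## 6. Proofs of the theorems

**Proof of Theorem 2.** Summing Proposition 9 over $s$ in (8) gives
$$\|V^{\rho_0}(M_kf)\|_2\lesssim\|f\|_2\qquad(\rho_0>2).\tag{15}$$
Interpolation between Propositions 9 and 11 shows that $f\mapsto\sup_k|(M_{s+1,k}-M_{s,k})f|$ has norm $O(2^{-cs})$ on each $L^{p_1}$, $1<p_1<\infty$. Summing again,
$$\Big\|\sup_k|M_kf|\Big\|_{p_1}\lesssim\|f\|_{p_1}.\tag{16}$$

Now restrict to finitely many $k$, and linearize the variation by a measurable choice of the indices $k_j(x)$. The map $f\mapsto(M_{k_{j+1}}f-M_{k_j}f)_j$ is bounded from $L^2$ to $L^2(\ell^{\rho_0})$ by (15), and from $L^{p_1}$ to $L^{p_1}(\ell^\infty)$ by (16). By Riesz–Thorin it is bounded from $L^p$ to $L^p(\ell^\rho)$, where
$$\frac1p=\frac{1-\theta}2+\frac\theta{p_1},\qquad\frac1\rho=\frac{1-\theta}{\rho_0}.$$
Taking $\rho_0$ near $2$, and $p_1$ near $1$ or $\infty$, covers every $\rho>\max(p,p/(p-1))$. Monotone convergence removes the restriction on $k$. ∎

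**Proof of Theorem 1.** Let $\nu_k$ be uniform on $\mathbb Z\cap[-\tau^k,\tau^k]$. For $\tau=2$ we have $\sup_N|A_Nf|\le2\sup_kM_k|f|$. So (16) gives the maximal inequality, the case $p=\infty$ being trivial.

Let $0\le f\in L^p$, with $1<p<\infty$. By Theorem 2, for each $\tau$ the sequence $M_kf$ converges almost everywhere to a finite limit. For $\tau^k\le N<\tau^{k+1}$,
$$(\tau^{-1}-o(1))M_kf\le A_Nf\le(\tau+o(1))M_{k+1}f .$$
Hence $\limsup_NA_Nf\le\tau^2\liminf_NA_Nf<\infty$ almost everywhere. Letting $\tau\downarrow1$ along a sequence proves almost everywhere convergence. Linearity extends this to all $f\in L^p$. The maximal inequality and dominated convergence give convergence in norm. ∎

**Remark.** Theorem 2 also contains the second main result of [5], its Theorem 1.3. Let $X$ be the group $\mathbb G_0$ of that paper, acting on itself by left translation. Its moment curve is $A_0(n)=g_1^ng_2^{n^2}\cdots g_d^{n^d}$ in the standard generators, so $A_0(n)^{-1}$ has the form $T(n)$. For a nonzero smooth compactly supported $\chi\ge0$, the weights $\tau^{-k}\chi(\tau^{-k}n)$ equal $(\int\chi)\,\nu_k(n)$, with $\nu_k$ as in (1), up to a summable $\ell^1$ error $O(\tau^{-k})$. This gives the variational estimate in the same range of $\rho$. The maximal estimate follows from Theorem 1 by positivity.
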